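# Sharp power growth of Sobolev norms for the defocusing cubic NLS with a convolution potential on $\mathbb T^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<s<2$. We construct arbitrarily small, time-independent, Hölder continuous potentials $V$ for which $i\partial_Tu=-\Delta u+V*u+|u|^2u$ on $\mathbb T^2$ has a solution with $\|u(T)\|_{H^s}\asymp T^{s-1}$ as $T\to\infty$. Such potentials are dense, and no solution can grow with a larger exponent. Thus Bourgain's conjectured subpolynomial bound fails for this standard model. The solution converges uniformly to a plane wave while its kinetic energy escapes to infinite frequency.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with normalized measure, consider

$$i\partial_Tu=-\Delta u+V*u+|u|^2u. \tag{1}$$

Here $(V*u)_j=V_ju_j$ in Fourier coefficients, and the $V_j$ are real and bounded. Conservation of mass and energy bounds the $H^1$ norm. Equation (1) is the standard model in KAM and normal form theory for NLS [BG, EK].

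For $V=0$, Bourgain [B3] asked whether $H^s$ norms with $s>1$ can be unbounded, and how fast they can grow. He conjectured the bound $O(T^\nu)$ for every $\nu>0$. We determine the fastest possible growth exponent in the class (1) for $1<s<2$.

### Previous results

*Upper bounds.* Polynomial bounds go back to Bourgain [B2] and Staffilani [S]. For $V=0$ and integer $s\ge2$, the bound $O(T^{s-1+\nu})$ is contained in Planchon–Tzvetkov–Visciglia [PTV].

*Finite growth.* Arbitrarily large finite growth for $V=0$ is due to Colliander–Keel–Staffilani–Takaoka–Tao [CKSTT], with time estimates by Guardia–Kaloshin [GK]. Guardia [Gu] extended these results to convolution potentials, and Giuliani [Gi] treated such potentials on irrational tori.

*Infinite growth.* Unbounded orbits were found by Hani [H] for truncated nonlinearities, and by Hani–Pausader–Tzvetkov–Visciglia [HPTV] on $\mathbb R\times\mathbb T^d$. In a recent preprint, Chen [C1] constructs unbounded orbits of (1) with $V=0$ for every $s>1$. His quantitative rate, for $s>2$, is
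$$\log\|u(T)\|_{H^s}\asymp\sqrt{\log T/\log\log T},$$
which is subpolynomial. Exponential growth is known for the nondispersive half-wave equation [C2].

I know of no earlier solution of (1), for any $V$, that grows like a positive power of time.

### New results

Let $\mathcal A^\alpha$ be the space of potentials with $V_j=V_{-j}\in\mathbb R$ and
$$\|V\|_{\mathcal A^\alpha}=\sum_j(1+|j|)^\alpha|V_j|<\infty.$$
For $0<\alpha<1$ these are real even functions in $C^\alpha\cap H^\alpha$.

**Theorem 1.** *Let $3/2<p<2$ and $0<\alpha<2-p$. For every sufficiently small $\sigma>0$ there is an explicit $V$, with $\|V\|_{\mathcal A^\alpha}\le C_{p,\alpha}\sigma$, that has the following property. For every sufficiently small $\varepsilon>0$, equation (1) has a solution $u\in C([0,\infty);H^p)$ with $\|u\|_{L^2}^2=\sigma$ and*

$$\Big\|u(T)-\int u(T)\Big\|_{H^s}\asymp\varepsilon(1+\varepsilon T)^{s-1}\qquad(T\ge0,\ 1\le s\le p).\tag{2}$$

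*The constants are independent of $\varepsilon$ and $T$. Moreover, for some $\theta_\infty\in\mathbb R$,*
$$\|u(T)-\sqrt\sigma\,e^{-i(2\sigma T+\theta_\infty)}\|_{L^\infty}\to0.$$

The datum is $O(\varepsilon)$-close to a plane wave in $H^p$. Since $\|\nabla u(T)\|_{L^2}\asymp\varepsilon$ for all $T$, the orbit is not precompact even in the energy space.

**Theorem 2.** *Let $(V_j)$ be real and bounded, and let $s>1$. Every solution $u\in C([0,\infty);H^s)$ of (1) satisfies $\|u(T)\|_{H^s}=O(T^{s-1+\nu})$ as $T\to\infty$, for every $\nu>0$.*

**Corollary 3.** *Let $1<s<2$ and $0<\alpha<\min(1/2,2-s)$. For a dense set of $V\in\mathcal A^\alpha$, equation (1) has a solution with $\|u(T)\|_{H^s}\asymp T^{s-1}$ as $T\to\infty$, and no solution has a larger growth exponent.*

Theorem 1 is the main result. Theorem 2 adapts known methods and is included to prove sharpness. Our potentials are specially tuned and are not smooth. The conjecture for $V=0$ itself is not decided here. We show that its conclusion is destroyed by arbitrarily small, compact, autonomous linear perturbations that commute with translations.

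### Method

Faou, Gauckler and Lubich [FGL] eliminate a plane wave using gauge invariance and mass conservation. The remaining modes acquire frequencies that depend on the mass. For generic mass these frequencies are nonresonant, which gives long-time stability.

We use their reduction at a *resonant* mass, $\sigma=V_0$. The leading interaction is then quadratic, and it merges orthogonal frequencies $a,b$ into $a+b$. On the set $|j|^2\in\{1,2,4,\dots\}$ it is a dyadic shell model of Desnyansky–Novikov and Katz–Pavlović type [KP]. This model carries the energy to frequency $t$ at time $t$, leaving amplitudes $O(1/t)$ behind. We solve the shell model forward in time and all other components backward from infinity.

This frequency set appears in Carles–Faou [CF]. Right triangles coupled through a background wave, and a forward–backward splitting, are also used in [C1], for a sequence of separate finite transfers. Here a single cascade runs through all scales.

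**Notation.** Sequences indexed by $j\in\mathbb Z^2\setminus\{0\}$ have norms $\|z\|_{\ell^2_s}=\||j|^sz_j\|_{\ell^2}$. We write $j^\perp$ for the rotation of $j$ by $\pi/2$. A sequence is *symmetric* if $z_{j^\perp}=z_j$, which implies $z_{-j}=z_j$. Once $\sigma$ is fixed, constants may depend on it, but never on $\varepsilon$ or on time.

## 2. Reduction to a three-wave system

### 2.1 The potential

For $n\ge0$ put $N_n=2^{n/2}$ and $\Lambda_n=\{j\in\mathbb Z^2:|j|=N_n\}$. Each $\Lambda_n$ consists of four points $\pm j,\pm j^\perp$. Let
$$\Lambda=\bigcup_n\Lambda_n,\qquad \Gamma=\{a+b:\ a,b\in\Lambda,\ a\cdot b=0,\ |a|\ne|b|\}.$$
These sets are disjoint, since $2^n+2^m$ is not a power of two when $n\neq m$. Fix $\beta\in(\alpha,2-p)$ and define

$$V_j=\begin{cases}\sigma,&j=0,\\ \sqrt{|j|^4+\sigma^2}-|j|^2,&j\in\Lambda,\\ \sigma|j|^{-\beta},&j\in\Gamma,\\0,&\text{otherwise.}\end{cases}$$

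There are $O(n)$ points of $\Gamma$ with $N_n\le|j|<N_{n+1}$, so $\|V\|_{\mathcal A^\alpha}\le C\sigma$. We assume $\sigma\le1/3$.

### 2.2 Eliminating the plane wave

A map of sequences is *of class $O_k$* if its $j$th component has the form
$$\sum_{r\ge k}\ \sum_{\pm}\ \sum_{\pm j_1\pm\dots\pm j_r=j}f^{\pm\dots\pm}_{j_1\dots j_r}\,z^\pm_{j_1}\cdots z^\pm_{j_r},\qquad |f^{\pm\dots\pm}_{j_1\dots j_r}|\le C^r,$$
where $z^+=z$ and $z^-=\bar z$. Such maps are real analytic near $0$ in $\ell^1$. The coefficient bounds are preserved under products and composition: intermediate frequencies are determined by the signed $j_i$, and the number of bracketings is at most exponential in $r$. All maps below commute with the rotation $j\mapsto j^\perp$.

Following [FGL], write
$$u=\sqrt\sigma\,e^{-i\theta}\Phi,\qquad \Phi=\varrho+w,\qquad\int w=0,\qquad\varrho=(1-\|w\|_{L^2}^2)^{1/2}.$$
Let $\Pi$ remove the mean. Then $u$ solves (1) provided

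$$\dot\theta=\sigma+\frac\sigma\varrho\operatorname{Re}\int|\Phi|^2\Phi,\qquad i\dot w=-\Delta w+V*w-\dot\theta w+\sigma\Pi(|\Phi|^2\Phi).\tag{3}$$

Indeed, the only remaining equation is $\dot\varrho=\sigma\operatorname{Im}\int|\Phi|^2\Phi$, and it follows from (3) by differentiating $\|w\|_{L^2}^2$.

For small $\|w\|_{L^\infty}$ we have $\dot\theta=2\sigma+O(\|w\|_{L^2}^2)$. Substituting the formula for $\dot\theta$ gives
$$i\dot w=-\Delta w+V*w+\sigma\bar w+\sigma\Pi(w^2+2|w|^2)+O_3(w).$$
The quadratic term has Hamiltonian $\sigma\int|w|^2(w+\bar w)$.

The linear part is diagonalized by the symplectic substitution
$$w_j=z_j\cosh\varphi_j-\bar z_{-j}\sinh\varphi_j,\qquad\tanh2\varphi_j=\frac{\sigma}{|j|^2+V_j}.$$
The new frequencies are
$$\Omega_j=\sqrt{(|j|^2+V_j)^2-\sigma^2}=|j|^2+d_j.$$
From the definition of $V$ and the inequality $V_j-\sigma^2|j|^{-2}\le d_j\le V_j$, we get

$$|d_j|\le\sigma,\qquad d_j=0\ \text{ on }\Lambda,\qquad d_j\ge\tfrac\sigma2|j|^{-\beta}\ \text{ on }\Gamma.\tag{4}$$

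The cubic Hamiltonian becomes
$$\sigma\sum_{a,b}\gamma(a,b)\,(z_az_b\bar z_{a+b}+\text{c.c.}),$$
plus terms $z_az_bz_{-a-b}+\text{c.c.}$ with bounded coefficients. The coefficient $\gamma$ is real, symmetric in $(a,b)$, and invariant under the rotation. Since $\varphi_j=O(\sigma|j|^{-2})$,
$$\gamma(a,b)=1+O\big(\sigma(|a|^{-2}+|b|^{-2}+|a+b|^{-2})\big).$$
In particular, with an absolute implied constant,

$$g_n:=\gamma(a,\pm a^\perp)=1+O(\sigma2^{-n})\qquad(a\in\Lambda_n).\tag{5}$$

### 2.3 One normal form step

If $a\cdot b\ne0$, then $|\Omega_a+\Omega_b-\Omega_{a+b}|\ge2-3\sigma\ge1$. Also $\Omega_a+\Omega_b+\Omega_{-a-b}\ge1$.

We remove the corresponding quadratic monomials by a substitution $z=\zeta+B(\zeta,\zeta)$. Here $B$ is symmetric and real-bilinear. Its coefficients are those of the monomials divided by the signed divisors above, so they are bounded. Inverting $I+2B(\zeta,\cdot)$ by its Neumann series gives

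$$i\dot\zeta_j=\Omega_j\zeta_j+\sigma\!\!\sum_{\substack{a+b=j\\a\cdot b=0}}\!\!\gamma(a,b)\zeta_a\zeta_b+2\sigma\!\sum_{b\cdot j=0}\!\gamma(j,b)\bar\zeta_b\zeta_{j+b}+O_3(\zeta)_j.$$

Now put $t=1+2\sigma\varepsilon T$ and $\zeta_j(T)=i\varepsilon e^{-i|j|^2T}v_j(t)$. Then

$$v'=-iDv+Q(v)+\varepsilon R(t,v),\qquad t\ge1,\tag{6}$$

where $D$ is multiplication by $d_j/(2\sigma\varepsilon)$ and
$$Q(v)_j=\frac12\sum_{\substack{a+b=j\\a\cdot b=0}}\gamma(a,b)v_av_b-\sum_{b\cdot j=0}\gamma(j,b)\bar v_bv_{j+b}.$$
On an $\ell^1$ ball of radius $c/\varepsilon$, the map $R$ is continuous and locally Lipschitz in $v$. For symmetric $v$ it satisfies the componentwise bound

$$|R(t,v)|\le\sum_{r\ge3}C^r\varepsilon^{r-3}|v|^{*r},\tag{7}$$

where $|v|^{*r}$ is the $r$-fold convolution.

Conversely, let $v\in C([1,\infty);\ell^2_p)$ solve (6), with $\varepsilon\sup_t\|v\|_{\ell^1}$ small. Reversing the substitutions gives a solution $u\in C([0,\infty);H^p)$ of (1) with mass $\sigma$. Each component of $B(\zeta,\zeta)$ may be differentiated termwise because $\zeta$ is continuous in $\ell^2_1$. Since $\|B(\zeta,\zeta)\|_{\ell^2_s}\lesssim\|\zeta\|_{\ell^1}\|\zeta\|_{\ell^2_s}$, we have

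$$\|w\|_{H^s}\asymp\varepsilon\|v\|_{\ell^2_s}\quad(0\le s\le p),\qquad\|w\|_{L^\infty}\lesssim\varepsilon\|v\|_{\ell^1}.\tag{8}$$

### 2.4 The geometry of $\Lambda$

Suppose $a+b=j\in\Lambda_n$, with $a\cdot b=0$ and $a,b\ne0$. Then $|a-b|=|j|$, so $a-b=\pm j^\perp$. Hence

$$n\ge1,\qquad a,b\in\Lambda_{n-1},\qquad b=\pm a^\perp.\tag{9}$$

Identify a real sequence $X=(X_n)_{n\ge0}$ with the symmetric sequence equal to $X_n$ on $\Lambda_n$ and zero elsewhere. Terms with index $-1$ are zero. By (9),

$$Q(X)=\mathcal K(X)+F(X),\qquad\mathcal K(X)_n=g_{n-1}X_{n-1}^2-2g_nX_nX_{n+1}.\tag{10}$$

Here $\mathcal K(X)$ is supported on $\Lambda$, and $F(X)$ is the restriction to $\Gamma$ of the first sum in $Q(X)$.

Write $Q(X+y)=Q(X)+L(X)y+Q(y)$. Define $(\mathcal T_ay)_{a+b}=\gamma(a,b)y_b$ when $a\cdot b=0$, with all other components zero. For symmetric $y$, (9) also gives

$$L(X)y=\sum_{a\in\Lambda}X_a(\mathcal T_a-\mathcal T_a^*)y-2\sum_ng_nX_{n+1}\mathbf 1_{\Lambda_n}\bar y.\tag{11}$$

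Thus $L(X)$ is skew-adjoint apart from one diagonal term on $\Lambda$. To control that term we need a lower bound on the $X_n$.

## 3. A robust cascade in the shell model

Self-similar solutions and $1/t$ decay for the usual dyadic model were studied by Barbato–Flandoli–Morandin [BFM]. Our scaling is different, and we need estimates that survive forcing of either sign.

**Proposition 4.** *Suppose $\|(g_n-1)\|_{\ell^2}$ is sufficiently small. There are a finitely supported $X^0$ and $\mu>0$ with the following property. Let $X$ be a real, continuous, piecewise $C^1$ solution in $\ell^2_4$, on $[1,t_*]$, of*

$$X'=\mathcal K(X)+e,\qquad X(1)=X^0,\qquad|e_n(t)|\le\mu t^{-5/2}\,\mathbf 1_{N_n\le t^{1.01}}.\tag{12}$$

*Then, with constants independent of $t_*$ and $e$,*

$$\sum_nN_n^2X_n^2\asymp1,\qquad|X_n|\lesssim t^{-1}(1+N_n/t)^{-4},\qquad X_n\ge-t^{-1.01}.\tag{13}$$

**Proof.** We may assume $1/2\le g_n\le2$.

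**Step 1: a self-similar profile.** We find a sequence with $0<c_0\le2$, $1/4\le c_n\le2$ for $n\geq1$, and $c_n\to1$, such that

$$c_n+g_{n-1}c_{n-1}^2-2g_nc_nc_{n+1}=0\qquad(n\ge0).\tag{14}$$

First let $g\equiv1$. For $m\ge2$, start from $c_m=c_{m+1}=x\in[1/2,1]$ and iterate downward:
$$c_{n-1}=\sqrt{c_n(2c_{n+1}-1)_+}.$$
The right side is nondecreasing in both arguments, and $c_{m-1}\le x$. By induction, $c_{n-1}\le c_n$. The choice $x=1/2$ gives $c_1=0$, and $x=1$ gives $c_1=1$. So some $x$ gives $c_1=1/2$.

A diagonal limit as $m\to\infty$ solves (14), with $1/2=c_1\le c_2\le\dots\le1$. By (14), its limit is $1$. If $c_0=0$, then (14) gives $c_2=1/2$, $c_3=3/4$ and $c_4=2/3$, contradicting monotonicity. Thus $c_0>0$.

The linearization of (14) at this solution is
$$(A\xi)_n=-(2c_{n+1}-1)\xi_n+2c_{n-1}\xi_{n-1}-2c_n\xi_{n+1}.$$
On $\ell^2$ we have $\langle A\xi,\xi\rangle=-\sum_n(2c_{n+1}-1)\xi_n^2$, and the coefficients $2c_{n+1}-1$ with $n\ge1$ have a positive lower bound. Hence $-A$ is a rank-one perturbation of a coercive operator, and is Fredholm of index zero. If $A\xi=0$, then $\xi_n=0$ for $n\ge1$, and the equation with $n=1$ gives $\xi_0=0$. So $A$ is invertible. The implicit function theorem, applied to $\ell^2$ perturbations of $c$ and $g$, gives the required profile for $g$ near $1$.

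Put $\lambda_n=2g_nc_{n+1}-1$. By (14), $\lambda_0=0$ and $\lambda_*:=\inf_{n\ge1}\lambda_n>0$.

**Step 2: setup.** Take
$$X_n^0=c_n\quad(n\le n_0),\qquad X^0_{n_0+1}=1/4,\qquad X_n^0=0\quad(n>n_0+1).$$
We choose constants in the order $K,\eta,h,n_1,n_0,\mu$, with $h,\mu\le1$.

Let $\tau=\log t$ and $Y_n=tX_n$. In this proof a dot denotes $d/d\tau$. Then
$$\dot Y_n=Y_n+g_{n-1}Y_{n-1}^2-2g_nY_nY_{n+1}+f_n,\qquad|f_n|\le\mu e^{-\tau/2}.$$
We work under the bootstrap assumption

$$X_n\ge-h^2t^{-1.01}\quad\text{for all }n,\tag{15}$$

which holds initially and will be improved in Step 5. It implies $Y_n\ge-h^2$.

Suppose that all $|Y_k|\le K$ on $[\tau-\vartheta,\tau]$, where $K\ge2$ and $\vartheta\le1/K$. Then $|\dot Y_k|\le8K^2$ there. The integrating factor in the equation for $Y_{n+1}$ lies between $e^{-5}$ and $e^5$. Therefore, with absolute constants $c,C>0$,

$$Y_{n+1}(\tau)\ge c\,\vartheta\min_{[\tau-\vartheta,\tau]}Y_n^2-C(h^2+\mu).\tag{16}$$

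**Step 3: an upper bound.** Let $E_n=\sum_{k\le n}2^{k-n}Y_k^2$. Then $E_n(0)\le8$, and telescoping gives
$$\dot E_n=2E_n-4g_nY_n^2Y_{n+1}+2\sum_{k\le n}2^{k-n}Y_kf_k.$$
Suppose $\sup_nE_n$ first reaches $K^2$ at time $\tau$, where $K>4$. The supremum is attained at some $n$, since $E_n\to0$ as $n\to\infty$. For this $n$,
$$Y_n^2=E_n-E_{n-1}/2\ge K^2/2.$$
Thus $|Y_n|\ge K/2$ on the preceding interval of length $1/(40K)$. That interval lies in positive time because $|Y_n(0)|\le2$. By (16), $Y_{n+1}(\tau)\ge cK-C$.

For a large absolute constant $K$, the left derivative of $E_n$ is then at most $2K^2+4K-K^2(cK-C)<0$. This is a contradiction. Hence $|Y_n|\le K$ for all $n$.

Next, there is $0<\eta\le\min(\lambda_*,10^{-3})$ such that, for all sufficiently small $h$ and $\mu$,

$$Y_n(\tau)\ge1/2\quad\Longrightarrow\quad Y_{n+1}(\tau)\ge\eta.\tag{17}$$

To see this, take $\vartheta=1/(64K^2)$. Each $Y_k$ changes by at most $1/8$ in time $\vartheta$. If $\tau\ge\vartheta$, apply (16). If $\tau<\vartheta$, then $Y_n(0)\ge3/8$, so $n\le n_0$. In that case $Y_{n+1}(0)\ge1/4$ and $Y_{n+1}(\tau)\ge1/8$.

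**Step 4: positivity in an expanding region.** Put
$$\xi_n=Y_n-c_n,\qquad S_n=Y_n+c_n,\qquad q=1-h,\qquad U=\sum_nq^n\xi_n^2.$$
In this step $C$ may depend on $K,\eta,c_0$, but not on $h,n_1,n_0,\mu$. Subtracting (14) gives
$$\dot\xi_n=(1-g_nS_{n+1})\xi_n+g_{n-1}S_{n-1}\xi_{n-1}-g_nS_n\xi_{n+1}+f_n.$$
Consequently
$$\tfrac12\dot U=\sum_nq^n(I_n+\xi_nf_n),\qquad I_n=(1-g_nS_{n+1})\xi_n^2-hg_nS_n\xi_n\xi_{n+1}.$$

Choose $n_1\ge3$ such that $|g_n-1|+|c_n-1|\le h^2$ for $n\ge n_1$. Assume temporarily that $U\le h^4q^{n_1}$. Then $|\xi_n|\le h^2$ for $n\le n_1$, and
$$1-g_nS_{n+1}=\begin{cases}-\lambda_n+O(h^2),&n<n_1,\\-Y_{n+1}+O(h^2),&n\ge n_1.\end{cases}$$
For small $h$ there are three cases.

* Suppose $1\le n<n_1$, or $n\ge n_1$ and $Y_{n+1}\ge\eta$. Young's inequality gives
$$I_n\le-\tfrac\eta2\xi_n^2+Ch^2\xi_{n+1}^2.$$
* Suppose $n\ge n_1$ and $Y_{n+1}<\eta$. By (17), $-h^2\le Y_n<1/2$. Thus $\xi_n\le-1/3$ and $S_n=|\xi_n|+2Y_n\ge(1-Ch^2)|\xi_n|$. Also $-\xi_{n+1}\ge1-\eta-h^2$ and $Y_{n+1}\ge-h^2$. Hence
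$$I_n\le-h(1-\eta-Ch)\xi_n^2.$$
* For $n=0$ we have $I_0\le Ch(\xi_0^2+\xi_1^2)$.

Summing these bounds,
$$\tfrac12\dot U\le-h(1-\eta-Ch)U-\tfrac\eta4(\xi_1^2+\xi_2^2)+Ch\xi_0^2+\sum_nq^n|\xi_nf_n|.$$

To control $\xi_0$, use
$$\dot\xi_0=O(|\xi_1|)+f_0,\qquad\dot\xi_1=g_0S_0\xi_0+O(|\xi_1|+|\xi_2|)+f_1.$$
Since $S_0\ge c_0$, these imply
$$\frac d{d\tau}(\xi_0\xi_1)\ge\frac{c_0}4\xi_0^2-C(\xi_1^2+\xi_2^2)-|\xi_0f_1|-|\xi_1f_0|.$$
Set $\widetilde U=U-\sqrt h\,\xi_0\xi_1=(1+O(\sqrt h))U$. Fix $h$ so small that $Ch\ll c_0\sqrt h$ and $C\sqrt h\ll\eta$. Since $2(1-\eta)\ge1.998$, applying Young's inequality to the forcing terms gives
$$\frac{d\widetilde U}{d\tau}\le-1.99\,h\,\widetilde U+C_h\mu^2e^{-\tau}.$$

Now $U(0)\le4q^{n_0}/h$. Taking $n_0$ large and $\mu$ small, we obtain
$$U(\tau)\le\tfrac12h^4q^{n_1}e^{-1.99h\tau}.$$
This closes the temporary assumption. For small $h$ and $n\le1.98\tau$ we have $q^{-n}\le e^{1.99h\tau}$, so $|\xi_n|\le h^2<c_n$. Therefore

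$$X_n(t)>0\qquad\text{for }n\le1.98\log t.\tag{18}$$

**Step 5: closing the bootstrap.** Let $X_n^-=\max(-X_n,0)$. By (15), almost everywhere,
$$(X_n^-)'\le4h^2t^{-1.01}X_n^-+|e_n|,\qquad X_n^-(1)=0.$$
Since $e_n$ vanishes for $t<N_n^{1/1.01}$, Gronwall's inequality gives $X_n^-\le C\mu N_n^{-1.5/1.01}$.

If $n>1.98\log t$, then $N_n>t^{0.99\log2}$, and
$$0.99\,(\log2)\,\frac{1.5}{1.01}=1.019\ldots>1.01.$$
Together with (18), this gives $X_n^-\le C\mu t^{-1.01}$ for every $n$. For small $\mu$ this strictly improves (15). So all the preceding bounds hold on $[1,t_*]$.

**Step 6: energy and tail.** The field $\mathcal K$ conserves $E=\sum N_n^2X_n^2$. Thus $|(\sqrt E)'|\le C\mu t^{-1.49}$, and $E\asymp1$ for small $\mu$. In particular $|X_n|\lesssim N_n^{-1}$.

For $H=\sum N_n^8X_n^2$, Hölder's inequality now gives
$$H'\lesssim\sum_nN_n^7X_n^2+t^2H^{1/2}\lesssim(H+t^6)^{5/6}.$$
Hence $H\lesssim t^6$, so $|X_n|\lesssim t^3N_n^{-4}$. Combined with $|X_n|\le K/t$, this proves (13). ∎

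## 4. Construction of the solution

Fix $\sigma$ small enough that Proposition 4 applies, as (5) allows. Choose
$$1<\kappa\le1.01,\qquad\kappa(p+\beta)<2,\qquad0<\delta<\min\{2p-3,\ 2-\kappa(p+\beta)\}.$$
Put
$$M=t^\kappa,\qquad\mathcal L=1+\log t,\qquad W(j)=(M+|j|)^p,\qquad[y]_t=\|Wy\|_{\ell^2}.$$
All sequences in this section are symmetric.

Call $j\in\Lambda$ *active* at time $t$ if $|j|\le M$. Let $P(t)$ set the real parts of the active components to zero and leave everything else unchanged. It is an orthogonal projection for the real inner product, and it commutes with $W$.

If $X$ satisfies (12), then (12) and (13) imply

$$\sum_n(1+N_n/M)^2\big(|X_n|+t|X_n'|\big)\lesssim\frac{\mathcal L}t,\qquad\sum_nN_n(1+N_n/M)|X_n|\lesssim1.\tag{19}$$

### 4.1 Nonlinear estimates

**Lemma 5.** *Let $X$ satisfy (12), let $[y]_t\le1$, and let $\varepsilon$ be small. Then*
$$[L(X)y]_t\lesssim\frac{\mathcal L}t[y]_t,\qquad[Q(y)]_t\lesssim M^{-1}[y]_t^2,\qquad[R(t,X+y)]_t\lesssim t^{-1-\delta}.$$

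**Proof.** The first bound follows from $|L(X)y|\lesssim|X|*|y|$, the inequality $W(a+b)\le(1+|a|/M)^pW(b)$, and (19).

For the second, fix $j$. The points $a$ with $a\cdot(j-a)=0$ lie on a circle. A circle meets each vertical line at most twice, so it has $O(r)$ lattice points with $|a|\le r$. Since $2(p-1)>1$, the sum of $|a|^{-2(p-1)}$ over its nonzero lattice points is bounded uniformly in $j$. Cauchy–Schwarz therefore gives
$$\sum_{a\cdot b=0}|f^{(1)}_af^{(2)}_bf^{(3)}_{a+b}|\lesssim\|f^{(1)}\|_{\ell^2_{p-1}}\|f^{(2)}\|_{\ell^2}\|f^{(3)}\|_{\ell^2}.$$
Use $W(a+b)\lesssim W(a)+W(b)$ in the first sum of $Q$, and $W(j)\le W(j+b)$ in the second. By duality,
$$[Q(y)]_t\lesssim\|y\|_{\ell^2_{p-1}}[y]_t\le M^{-1}[y]_t^2.$$

For the third, note that $\|y\|_{\ell^1}\lesssim M^{1-p}[y]_t$. Expand $(|X|+|y|)^{*r}$ in (7). The term without $y$ has weighted norm at most $M^p(C\mathcal L/t)^r$. In every other term, put $W$ on the $y$ factor with the largest frequency, and put $(1+|a|/M)^p$ on each factor $X_a$. Young's inequality bounds the sum of these terms by $C^r(\mathcal L/t+M^{1-p})^{r-1}$. Summing over $r$ gives
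$$[R(t,X+y)]_t\lesssim M^p\mathcal L^3t^{-3}+\mathcal L^2t^{-2}+M^{2-2p}\lesssim t^{-1-\delta}.\qquad∎$$

From now on we decrease $\delta$ so that also $\delta\le\kappa-1$.

The forcing $F(X)$ in (10) is not small, but it is supported on $\Gamma$, where $D$ is invertible. Define $G=(iD)^{-1}F(X)$ on $\Gamma$, and $G=0$ elsewhere. By (4), $|G_j|\lesssim\varepsilon|j|^\beta(|X|*|X|)_j$. Since $p+\beta<2$, (19) gives

$$[G]_t+t[G']_t\lesssim\varepsilon M^{p+\beta}\mathcal L^2t^{-2}\lesssim\varepsilon t^{-\delta}\mathcal L^{-1}.\tag{20}$$

### 4.2 The backward linear problem

**Lemma 6.** *Let $X$ satisfy (12) on $[1,\infty)$. Let $f$ be piecewise continuous in $\ell^1$, with $Pf=f$ and $[f(t)]_t\le At^{-1-\delta}$. Then*

$$\psi'=-iD\psi+PL(X)\psi+f\tag{21}$$

*has a solution $\psi\in C([1,\infty);\ell^2_p)$ with $P\psi=\psi$ and $[\psi(t)]_t\lesssim At^{-\delta}$. If $\psi^{t_1}$ is the solution vanishing at $t_1$, then $[\psi(t)-\psi^{t_1}(t)]_t\lesssim At_1^{-\delta}$ for $t\le t_1$.*

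**Proof.** The coefficients of (21) are bounded operators on $\ell^2_p$ and on $\ell^1$. The condition $P\psi=\psi$ propagates backward in time, because an active component stays active at later times and its real part is then constant.

Consider a solution with $P\psi=\psi$. The skew part of (11) contributes
$$\operatorname{Re}\langle(\mathcal T_a-\mathcal T_a^*)\psi,W^2\psi\rangle=\sum_{b\cdot a=0}\gamma(a,b)\big(W(a+b)^2-W(b)^2\big)\operatorname{Re}(\psi_b\bar\psi_{a+b}).$$
Here $1\le W(a+b)/W(b)\le(1+|a|/M)^2$. So the modulus of this expression is at most
$$C\frac{|a|}M\Big(1+\frac{|a|}M\Big)[\psi]_t^2.$$
After multiplication by $X_a$ and summation, (19) bounds the total by $CM^{-1}[\psi]_t^2$.

At $j\in\Lambda_n$, the last term of (11) contributes
$$2g_nX_{n+1}W(j)^2\big((\operatorname{Im}\psi_j)^2-(\operatorname{Re}\psi_j)^2\big).$$
If $j$ is active, then $\operatorname{Re}\psi_j=0$ and $X_{n+1}\ge-t^{-1.01}\ge-M^{-1}$. If $j$ is not active, then $|X_{n+1}|\lesssim N_n^{-1}\le M^{-1}$. In both cases the contribution is at least $-CM^{-1}W(j)^2|\psi_j|^2$.

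The term $-iD\psi$ contributes nothing, and $W$ increases with $t$. Thus
$$\frac d{dt}[\psi]_t^2\ge-Ct^{-\kappa}[\psi]_t^2-2[\psi]_t[f]_t.$$
Since $\kappa>1$, it follows that for $t\le t_1$,
$$[\psi(t)]_t\lesssim[\psi(t_1)]_{t_1}+\int_t^{t_1}[f(r)]_r\,dr.$$
Apply this to $\psi^{t_1}$ and to differences of two such solutions, and let $t_1\to\infty$. ∎

### 4.3 The fixed point

Let
$$\mathcal Y=\{y\in C([1,\infty);\ell^1):\ y\text{ symmetric},\ [y(t)]_t\le\varepsilon^{2/3}\text{ for all }t\}.$$
This is a closed convex set for the topology of locally uniform convergence. Write
$$\mathcal N=L(X)y+Q(y)+\varepsilon R(t,X+y).$$

*Forward step.* Given $y\in\mathcal Y$, solve

$$X'=\mathcal K(X)+(I-P)\mathcal N,\qquad X(1)=X^0.\tag{22}$$

This is a locally Lipschitz equation for a real sequence $X\in\ell^2_4$ supported on $\Lambda$. It is piecewise continuous in $t$, and only the finitely many active components are forced.

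As long as $\|\mathcal N\|_{\ell^\infty}\le\mu t^{-5/2}$, condition (12) holds. Lemma 5 then gives, for small $\varepsilon$,
$$\|\mathcal N\|_{\ell^\infty}\le M^{-p}[\mathcal N]_t\le C\varepsilon^{2/3}\mathcal L\,t^{-1-p}\le\tfrac\mu2t^{-5/2},$$
because $p>3/2$. The same estimate holds at $t=1$. By continuity and the $\ell^2_4$ bound in Step 6, $X$ is global and satisfies (12).

*Backward step.* With this $X$ and the corresponding $G$, put
$$f=-G'+P\big(L(X)G+Q(y)+\varepsilon R(t,X+y)\big).$$
We have $Pf=f$, because $G$ is supported on $\Gamma$. Lemma 5 and (20) give $[f]_t\lesssim\varepsilon t^{-1-\delta}$. Let $\psi$ be given by Lemma 6, and define $\Psi(y)=G+\psi$. Then
$$[\Psi(y)(t)]_t\le C\varepsilon t^{-\delta}\le\varepsilon^{2/3}.$$
So $\Psi$ maps $\mathcal Y$ into itself.

*Continuity.* Suppose $y^k\to y$ in $\mathcal Y$. Continuous dependence in (22) gives locally uniform convergence of $X^k$ and $(X^k)'$ in $\ell^2_4$. Hence $G^k$ and $f^k$ converge locally uniformly in $\ell^1$. For fixed $t_1$, so do the solutions of (21) vanishing at $t_1$. The uniform error bound in Lemma 6 then gives $\Psi(y^k)\to\Psi(y)$.

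*Compactness.* The functions in $\Psi(\mathcal Y)$ are bounded in $\ell^2_p$, which embeds compactly in $\ell^1$. For fixed $\varepsilon$, their derivatives are uniformly bounded in $\ell^1$ on bounded intervals. By Arzelà–Ascoli, $\Psi(\mathcal Y)$ is relatively compact.

The Schauder–Tychonoff theorem gives a fixed point $y=G+\psi\in C([1,\infty);\ell^2_p)$. Since $iDG=F(X)$, it satisfies
$$y'=-iDy+F(X)+P\mathcal N.$$
Add (22), and use (10) and $DX=0$. This shows that $v=X+y$ solves (6).

### 4.4 Proof of Theorem 1

Let $1\le s\le p$. By (13), $\|X\|_{\ell^2_s}\lesssim t^{s-1}$. Also, for $c>0$,
$$\sum_{N_n\le ct}N_n^2X_n^2\le Cc^2.$$
For small $c$, at least half of $\sum N_n^2X_n^2\asymp1$ therefore comes from $N_n>ct$. Hence $\|X\|_{\ell^2_s}\gtrsim t^{s-1}$. Since $\|y\|_{\ell^2_s}\le\varepsilon^{2/3}$, we obtain $\|v\|_{\ell^2_s}\asymp t^{s-1}$.

Furthermore,
$$\|v\|_{\ell^1}\lesssim\mathcal L/t+t^{1-p},\qquad\|v\|_{\ell^2}\lesssim\mathcal L/t.$$
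So Section 2.3 produces a solution $u$ of (1), and (8) gives (2). It also gives $\|w\|_{L^\infty}\to0$, and hence $\varrho\to1$. Finally, $\dot\theta-2\sigma=O(\|w\|_{L^2}^2)$ is integrable in time, so $\theta(T)-2\sigma T$ converges. ∎

### 4.5 Proof of Corollary 3

Choose $p\in(3/2,2)$ with $p\ge s$ and $\alpha<2-p$. Trigonometric polynomials are dense in $\mathcal A^\alpha$. Let $V^0$ be one, with spectrum in $|j|<r$ for an integer $r\ge1$.

Put $m=(r,0)$ and $\lambda=4r$. The cosets $\pm m+\lambda\mathbb Z^2$ are disjoint from each other and from the spectrum of $V^0$. With $V$ and $u$ from Theorem 1, set $\widetilde V_{\pm(m+\lambda j)}=\lambda^2V_j$, and let $\widetilde V$ agree with $V^0$ at all other frequencies. By scaling and Galilean covariance,
$$\widetilde u(T,x)=\lambda e^{i(m\cdot x-|m|^2T)}\,u\big(\lambda^2T,\lambda(x-2mT)\big)$$
solves (1) with potential $\widetilde V$. It satisfies $\|\widetilde u(T)\|_{H^s}\asymp T^{s-1}$ as $T\to\infty$.

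Moreover, $\|\widetilde V-V^0\|_{\mathcal A^\alpha}\le C_r\sigma$, and $\sigma$ can be arbitrarily small. Optimality of the exponent is Theorem 2, proved next. ∎

## 5. Proof of Theorem 2

In this section $t$ is the physical time. We use Bourgain's Strichartz estimate [B1]: for every $\nu>0$,
$$\|e^{it\Delta}f\|_{L^4([0,1]\times\mathbb T^2)}\le C_\nu\|f\|_{H^\nu}.$$

Fix $T\ge1$ and put $Z=1+\sup_{[0,T]}\|u\|_{H^s}$. Let $N\ge100$ be dyadic. Write $A\preceq B$ if $A\le C_\nu(NZ)^\nu B$ for every $\nu>0$, with $C_\nu$ independent of $N$ and $T$.

The $H^1$ bound, Sobolev embedding and interpolation give $\|u\|_{L^\infty}\preceq1$ on $[0,T]$. The tame product estimate then gives
$$\|V*u+|u|^2u\|_{H^r}\preceq\|u\|_{H^r}\qquad(r=1,s).$$

Let $P_N$ be a smooth real Littlewood–Paley multiplier supported in $N/2\le|j|\le2N$. Split $u=l+k$ by a smooth multiplier, so that $l$ has spectrum in $|j|\le N/10$ and $k$ has spectrum in $|j|\ge N/20$. Put $\mathcal R=(i\partial_t+\Delta)k$ and $a=N^{-s}Z$. On any interval $I\subset[0,T]$ of length at most one, the Strichartz estimate and Duhamel's formula give

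$$\|k\|_{L^\infty_IL^2}+\|k\|_{L^4(I\times\mathbb T^2)}+\|\mathcal R\|_{L^\infty_IL^2}\preceq\min(a,N^{-1}).\tag{23}$$

We claim that

$$\Big|\int_I\frac d{dt}\|P_Nu\|_{L^2}^2\,dt\Big|\preceq N^{-1}a^2.\tag{24}$$

With $g=P_N^2u=P_N^2k$, the derivative equals $2\operatorname{Im}\int|u|^2u\,\bar g$. Expand
$$|u|^2u=|l|^2l+2|l|^2k+l^2\bar k+O\big((|l|+|k|)|k|^2\big).$$
The first term is orthogonal to $g$. The last contributes $\preceq\|k\|_{L^4(I\times\mathbb T^2)}^3\preceq N^{-1}a^2$.

For the second term, the kernel of $P_N^2$ has first absolute moment $O(N^{-1})$. Hence
$$2\Big|\operatorname{Im}\int|l|^2k\bar g\Big|=\big|\langle[P_N^2,|l|^2]k,k\rangle\big|\lesssim N^{-1}\|\nabla|l|^2\|_{L^2}\|k\|_{L^4}^2.$$
Its time integral is $\preceq N^{-1}a^2$.

For the third term, put $\phi=\bar l^{\,2}$, $\chi=(-\Delta)^{-1}g$ and $J=\int\phi k\chi$. Integration by parts gives
$$iJ'=2\int\phi kg+\int k\big[(i\phi_t-\Delta\phi)\chi-2\nabla\phi\cdot\nabla\chi\big]+\int\phi\big[\mathcal R\chi+k(-\Delta)^{-1}P_N^2\mathcal R\big].$$
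We have
$$\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^2}\preceq1,\qquad\|\phi_t\|_{L^2}+\|\Delta\phi\|_{L^2}\preceq N,$$
and $\|\chi\|_{L^4}+N^{-1}\|\nabla\chi\|_{L^4}\lesssim N^{-2}\|k\|_{L^4}$. By (23), the last two integrals contribute $\preceq N^{-1}a^2$ over $I$, and $|J|\preceq N^{-2}a^2$. Thus $|\int_I\int\phi kg|\preceq N^{-1}a^2$. Since $\int\phi kg$ is the complex conjugate of $\int l^2\bar k\bar g$, this proves (24).

Sum (24) over unit time intervals, multiply by $N^{2s}$, and sum over dyadic $N\ge K$. Use the $H^1$ bound for the lower frequencies. For small $\nu>0$ this gives
$$Z^2\le CK^{2s-2}+C_\nu TK^{-1+\nu}Z^{2+\nu}.$$
Choose $K$ to be a large constant times $(TZ^\nu)^{1/(1-\nu)}$, so that the last term is at most $Z^2/2$. Then
$$Z\le C_\nu(TZ^\nu)^{(s-1)/(1-\nu)}.$$
Since $\nu$ can be arbitrarily small, Theorem 2 follows. ∎
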